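\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfz}{\mathfrak{z}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\mrd}{\mathrm{d}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\eps}{\varepsilon}

\title[Optimal regularity of the Yang--Mills measure]{The optimal regularity of the Yang--Mills measure on compact surfaces}
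\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every compact surface, every compact connected structure group and every principal bundle, we construct a random distributional connection whose holonomies have the Yang--Mills law and whose integrals along geodesic segments of length $r$ are uniformly $O(r\log^{3/4}(1/r))$. We prove that no gauge does better. The Gaussian free field reaches $r\log(1/r)$, so in its best gauge the Yang--Mills field is strictly more regular than the free field. We also find the optimal bound for integrals around thin quadrilaterals. The proof alternates a midpoint construction on dyadic lattices with a minimax gauge, which is controlled by the Leighton--Shor theorem from optimal matching.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact surface, $G$ a non-trivial compact connected Lie group with Lie algebra $\mfg$, and $P\to\Sigma$ a principal $G$-bundle. This paper concerns the Yang--Mills (YM) measure on connections on $P$, which is written informally as
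\[
\mrd\mu(A)\propto\exp\Big(-\frac12\int_\Sigma|F_A|^2\Big)\,\mrd A\;,
\]
where $F_A$ is the curvature of $A$. It has a rigorous meaning as the law of a family of random holonomies \cite{Dri89,GKS89,Sen97,Lev03,Lev06,Lev10}.

Holonomies determine a connection only up to gauge, and the regularity of the connection depends on the gauge. For the torus and simply connected $G$, Chevyrev \cite{Che19} constructed a random distributional $1$-form $A$ which has the YM holonomies along axis-parallel loops and satisfies $|A(\ell)|\lesssim|\ell|^\alpha$ on axis-parallel segments $\ell$, for any given $\alpha<1$. On the H\"older scale this is the regularity of the Gaussian free field (GFF), which has since served as the benchmark for the problem. Our aim is to find the best possible regularity, on every compact surface and every bundle.

\subsection*{Outline of results}

Throughout, $\Sigma$ is a compact connected smooth Riemannian surface, not necessarily orientable. Its boundary may be empty. Otherwise we take it to be geodesic and impose free boundary conditions. The YM measure depends on the metric only through the area measure, and every smooth area measure comes from such a metric.

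A \emph{segment} is a short oriented geodesic, and $A(\ell)$ is the integral of $A$ along $\ell$ in one of finitely many fixed local sections of $P$. For segments $\ell$ from $x$ to $y$ and $\bar\ell$ from $\bar x$ to $\bar y$, set $d(\ell,\bar\ell)=d(x,\bar x)\vee d(y,\bar y)$, and let $\Box(\ell,\bar\ell)$ be the closed geodesic polygon with corners $x,y,\bar y,\bar x$. The space $\Omega_{\log}(P)$ of distributional connections is defined in Section~\ref{sec:hol}.

\begin{theorem}\label{thm:main}
For all $\Sigma$, $G$ and $P$ as above, there exist a random connection $A\in\Omega_{\log}(P)$, constants $c,C>0$, and a random variable $Z\ge1$ with $\E e^{cZ^2}<\infty$, such that the following hold.
\begin{enumerate}
\item[(i)] Almost surely, for all segments $\ell$ and all segments $\bar\ell$ with $0<\delta:=d(\ell,\bar\ell)\le|\ell|$,
\begin{align}
|A(\ell)|&\le|\ell|\Big(C\log^{3/4}\frac1{|\ell|}+Z\log^{1/2}\frac1{|\ell|}\Big)\;,\label{eq:growth}\\
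|A(\Box(\ell,\bar\ell))|&\le(|\ell|\delta)^{1/2}\Big(C\log^{1/2}\frac1\delta+Z^{3/2}\Big)\;.\label{eq:area}
\end{align}
\item[(ii)] Almost surely, the holonomy $\hol(A,\gamma)$ is defined simultaneously for all piecewise $\mcC^{1,\beta}$ paths $\gamma$ and all $\beta>0$. For any such loops $\gamma_1,\dots,\gamma_n$ with a common base point and any measurable $\Ad$-invariant $F:G^n\to\R$, the variable $F(\hol(A,\gamma_1),\dots,\hol(A,\gamma_n))$ has the law prescribed by the YM measure on $P$.
\end{enumerate}
\end{theorem}

Here $\Ad$-invariant means invariant under simultaneous conjugation. Our second result shows that the leading terms in \eqref{eq:growth} and \eqref{eq:area} have the right order, whatever gauge is used.

\begin{theorem}\label{thm:lower}
There is $c>0$ with the following property. Let $A$ be a random additive $\mfg$-valued function on the segments in a small ball of $\Sigma$, such that $\sup_\ell|A(\ell)|/|\ell|^\alpha<\infty$ almost surely for some $\alpha>\frac12$. Suppose that $\Ad$-invariant functions of its holonomies along piecewise geodesic loops have the YM law. Then almost surely
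\[
\limsup_{|\ell|\to0}\frac{|A(\ell)|}{|\ell|\log^{3/4}(1/|\ell|)}\ge c\;.
\]
Moreover, almost surely on the event that this upper limit is finite,
\[
\limsup_{\substack{|\ell|\to0\\ 0<\delta=d(\ell,\bar\ell)\le|\ell|}}\frac{|A(\Box(\ell,\bar\ell))|}{(|\ell|\delta\log(1/\delta))^{1/2}}\ge c\;.
\]
\end{theorem}

The assumption $\alpha>\frac12$ is the one under which holonomies are defined by Young integration.

\begin{remark}
Let $\Sigma$ be the flat torus and $P$ the trivial bundle. Then \eqref{eq:growth} and \eqref{eq:area} bound the norm $|A|_\alpha$ of \cite{Che19} for all $\alpha<1$ at once. By the embeddings in \cite[Sec.~3.4]{Che19}, Theorem~\ref{thm:main} therefore contains the main theorem of that paper.
\end{remark}

\begin{remark}
A GFF $\Psi$ has thick points \cite{HMP10}, near which $|\Psi(\ell)|$ is of order $|\ell|\log(1/|\ell|)$ for arbitrarily short $\ell$. No bounded perturbation of a GFF can therefore satisfy \eqref{eq:growth}.
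\end{remark}

The origin of the exponent $\frac34$ is easiest to see for $G=U(1)$, where $\mrd A$ is locally a white noise $\xi$. If $|A(b)|\le S|b|$ on all bonds $b$ of a lattice of mesh $2^{-n}$, then $|\xi(D)|$ is at most $S$ times the perimeter of $D$, for every union of plaquettes $D$. By linear programming duality this is the only obstruction to finding such a gauge. The smallest possible $S$ is of order $n^{3/4}$, by a Gaussian form of the theorem of Leighton and Shor \cite{LS89,Tal14,DW23}.

To use this for non-Abelian $G$, we refine the lattice one bisection at a time. In a suitable gauge each new bond carries a conditionally symmetric sub-Gaussian increment. We group the scales into blocks of geometrically growing length, and apply the minimax gauge at the end of each block. The gauge is then adapted to the refinement, so the increments keep their martingale structure, and the non-linear errors are summable.

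The proof has three parts. Section~\ref{sec:hol} introduces $\Omega_{\log}(P)$ and its holonomies. Section~\ref{sec:det} defines the gauge on a square and bounds the non-linear errors. Section~\ref{sec:prob} gives the probabilistic estimates and ends with the proofs of the two theorems.

\subsection*{Earlier work and further directions}

Chandra, Chevyrev, Hairer and Shen \cite{CCHS22} extended the spaces of \cite{Che19} to segments of all directions. Chevyrev and Shen \cite{CS23} showed that, on the trivial bundle over the torus and for any connected $G$, the YM measure is represented by a GFF plus a $\mcC^{1-\kappa}$ remainder with all moments. Chevyrev, Klose and Mohamed \cite{CKM26} reached the same H\"older regularity on the unit square through a rough Uhlenbeck theorem, and posed the regularity theory on arbitrary compact surfaces as an open problem. On general surfaces, random connections were constructed in Morse gauges by Dang and Nohra \cite{DN26} and by Chhaibi, Dang, Guedes Bonthonneau, Rivi\`ere and T\^o \cite{CDGRT26}. These gauges are of axial type, and an axial gauge loses half a derivative compared with the GFF. To our knowledge, Theorem~\ref{thm:main} is the first to reach GFF regularity on general surfaces and bundles, and the first to go beyond it on any surface.

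Several ideas are borrowed. From \cite{Che19} we take the description of a connection as an additive function on segments, the strategy of fixing the gauge from coarse lattices to fine ones, and the use of simple connectedness to start this induction. The passage from segments to curves follows \cite{CCHS22}. The bisection step is modelled on the L\'evy--Ciesielski construction of Brownian motion. That a non-linear choice of primitive can beat the linear one at a critical exponent is familiar from the work of Bourgain and Brezis \cite{BB03}.

We do not determine the best constant in \eqref{eq:growth}. For a scalar version of the underlying isoperimetric problem, the existence of a leading constant was recently proved in \cite{COP26}. We do not claim that the power $Z^{3/2}$ in \eqref{eq:area} is optimal. Our gauge also depends on auxiliary choices, and we prove no stability statement like that of \cite{CKM26}.

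\section{Notation and conventions}

We write $a\lesssim b$ if $a\le Cb$ for a deterministic constant $C$. Unless stated otherwise, $C$ depends only on $\Sigma$, $G$, $P$ and choices that are fixed once and for all.

\subsection{Groups}

Fix an $\Ad$-invariant inner product on $\mfg$. The universal cover of $G$ is a Riemannian product $\tilde G=\mfz\times K$, where $\mfz$ is the centre of $\mfg$ and $K$ is compact and simply connected. Let $\Gamma$ be the kernel of $\tilde G\to G$. In any of these groups, $|x|$ is the distance from $x$ to the identity, and $\log x$ is a measurable choice of logarithm with $|\log x|=|x|$. We set $x^{1/2}=\exp(\frac12\log x)$.

We give $G$ its Haar probability measure and $\tilde G$ the lift of this measure. The kernel of $e^{t\Delta/2}$ on $\tilde G$, or on one of its two factors, is denoted by $\hk_t$. The kernel on $G$ is $\hk^G_t$.

The holonomy of a $1$-form $a$ along $\gamma$ is $y(1)$, where $y'=y\,a(\gamma')$ and $y(0)=1$. Gauge transformations act by $a^g=\Ad_ga-\mrd g\,g^{-1}$, and on the bonds of a graph by $U^g(x,y)=g(x)U(x,y)g(y)^{-1}$.

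\subsection{The Yang--Mills measure}\label{subsec:YM}

A \emph{graph} $\G$ is a finite graph embedded in $\Sigma$ with piecewise smooth edges, which contains $\partial\Sigma$ and whose faces are discs. Orient its edges and faces arbitrarily. Then $H^2(\Sigma;\Gamma)$ is the quotient of the group of families $z=(z_f)$ in $\Gamma$, indexed by the faces, by the subgroup of families $(c(\partial f))_f$, where $c$ is a $\Gamma$-valued function on the edges. The obstruction class $o(P)$, recalled in Section~\ref{subsec:sampling}, is a coset of this subgroup. The discrete YM measure on $G$-valued functions $U$ on the edges is
\begin{equation}\label{eq:DS}
\mu^\G_P(\mrd U)\propto\sum_{z\in o(P)}\ \prod_f\hk_{|f|}\big(\hat U(\partial f)z_f\big)\,\mrd U\;,
\end{equation}
where $|f|$ is the area of $f$ and $\hat U$ is any lift of $U$ to $\tilde G$; see \cite{Sen97} and \cite[Sec.~2]{Lev06}. If $\partial\Sigma\neq\emptyset$ or $G$ is simply connected, there is only one coset and the density is $\prod_f\hk^G_{|f|}(U(\partial f))$.

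These measures and their normalising constants are invariant under refinement of the graph, by the invariance of Haar measure and the semigroup property. This defines the YM law for piecewise geodesic loops. For more general loops it is the limit in law along inscribed geodesic polygons, in agreement with the constructions of \cite{Lev03,Lev06,Lev10}.

Let $f$ be a face of a fixed graph whose closure is an embedded disc, and let $\G$ refine this graph. The \emph{free measure} on the edges of $\G$ in $f$ is the probability measure $\prod_{f'\subset f}\hk^G_{|f'|}(U(\partial f'))\,\mrd U$. Under it, the holonomy of a simple loop enclosing area $s$ has density $\hk_s^G$. We will use that, with $C$ independent of $\G$,
\begin{equation}\label{eq:dom}
\text{the marginal of $\mu^\G_P$ on $f$ is at most $C$ times the free measure.}
\end{equation}
To see this, drop the constraint on $z$ in \eqref{eq:DS}, integrate out the edges inside the other faces of the fixed graph, and bound the heat kernels of those faces by their suprema.

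\subsection{Lattices and $1$-forms}

Let $Q=[0,1]^2$. For $n\in\{0,\frac12,1,\frac32,\dots\}$, let $\Lambda_n$ be the rectangular lattice in $Q$ with horizontal mesh $2^{-\lceil n\rceil}$ and vertical mesh $2^{-\lfloor n\rfloor}$. Its \emph{grid} is the union of its bonds. The set of its closed cells is $\mcP_n$, and each $p\in\mcP_n$ has area $|p|=4^{-n}$. A bond $e_p$ of $\Lambda_{n+1/2}$ bisects $p$ into two cells $p',p''$.

A \emph{form of level $n$} is a vector-valued function $a$ on the oriented bonds of $\Lambda_n$ which changes sign under reversal. We identify it with a $1$-form on $Q$ as follows. Suppose that $a$ has values $b,t,l,r$ on the bottom, top, left and right sides of a cell, directed rightwards and upwards. In affine coordinates $(u,v)\in[0,1]^2$ on this cell, the $1$-form is
\[
\big((1-v)b+vt\big)\,\mrd u+\big((1-u)l+ur\big)\,\mrd v\;.
\]
A form of level $n$ is then also a form of level $n+\frac12$: each bisected bond passes half of its value to each half, and $e_p$ receives the average of the two sides parallel to it. The norm $\|a\|=\max_b|a(b)|/|b|$, taken over bonds, does not depend on the level used to compute it. We have $|a|_\infty\lesssim\|a\|$ and $|\mrd a|_\infty\lesssim2^n\|a\|$. A function $\phi$ on the vertices is interpolated bilinearly, so that $\mrd\phi(x,y)=\phi(y)-\phi(x)$.

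For $p\in\mcP_n$, let $\theta_p$ be the real form of level $n+\frac12$ equal to $1$ on $e_p$ and to $0$ on all other bonds. It is supported in $p$, vanishes along $\partial p$, and satisfies $\mrd\theta_p=\pm2|p|^{-1}(\mathbf 1_{p'}-\mathbf 1_{p''})$. The functions $\frac12|p|^{1/2}\mrd\theta_p$, over all cells of all levels, form an orthonormal Haar system. Hence
\begin{equation}\label{eq:Bessel}
\sum_p|p|\Big(\int_QF\,\mrd\theta_p\Big)^2\le4|F|_{L^2}^2\qquad\text{for all }F\in L^2(Q)\;.
\end{equation}

\section{Holonomy on distributions}\label{sec:hol}

Fix a finite cover of $\Sigma$ by geodesically convex balls $V$ of diameter less than $\frac1{10}$, so small that geodesics in $\bar V$ depend smoothly on their endpoints. Fix a smooth section of $P$ over each $\bar V$. If $P$ is trivial, we take the restrictions of one global section. A segment is an oriented geodesic in one of these balls, and $[x,y]$ is the segment from $x$ to $y$.

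Call a $1$-form $a$ \emph{regular} if $a$ and $\mrd a$ are in $L^\infty$. These are the flat forms of Whitney \cite{Whi57}. They can be integrated along Lipschitz paths, obey Stokes' theorem, and are preserved by Lipschitz gauge transformations. A connection is regular if its form in each $V$ is regular.

For segments $\ell,\bar\ell$ in $V$, parametrised by $[0,1]$, let $s\mapsto\Phi(s,t)$ be the geodesic from $\ell(t)$ to $\bar\ell(t)$. With $\delta=d(\ell,\bar\ell)$, we have $|\partial_s\Phi|\lesssim\delta$ and $|\partial_t\Phi|\lesssim|\ell|+\delta$. Stokes' theorem gives, for regular $a$,
\begin{align}
|a(\ell)-a(\bar\ell)|&\lesssim(|a|_\infty+|\mrd a|_\infty)\,\delta\;,\label{eq:stokes1}\\
|a(\Box(\ell,\bar\ell))|&\lesssim|\ell|\min(|a|_\infty,\delta|\mrd a|_\infty)\le|\ell|\big(\delta|a|_\infty|\mrd a|_\infty\big)^{1/2}\quad\text{if }\delta\le|\ell|\;.\label{eq:stokes2}
\end{align}

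\begin{definition}
A function $a$ on the segments in $V$ is \emph{additive} if it changes sign under reversal and $a([x,y])=a([x,z])+a([z,y])$ whenever $z\in[x,y]$. We extend it to geodesic polygons by summation, and set
\[
|a|_{\log}=\sup_{|\ell|>0}\frac{|a(\ell)|}{|\ell|\log^{3/4}(1/|\ell|)}+\sup_{0<\delta=d(\ell,\bar\ell)\le|\ell|}\frac{|a(\Box(\ell,\bar\ell))|}{(|\ell|\delta\log(1/\delta))^{1/2}}\;.
\]
The space $\Omega_{\log}(P)$ consists of the families $A$ of $\mfg$-valued additive functions, one for each $V$, for which there are regular connections $A_k$ on $P$ such that, in every $V$,
\[
\sup_k|A_k|_{\log}<\infty\qquad\text{and}\qquad\sup_\ell|A_k(\ell)-A(\ell)|\to0\;.
\]
\end{definition}

\begin{proposition}\label{prop:hol}
Let $A$ and $A_k$ be as in the definition, and let $\gamma$ be piecewise $\mcC^{1,\beta}$ with $\beta\in(0,1]$. Then $\hol(A_k,\gamma)$ converges to a limit $\hol(A,\gamma)$ which depends only on $A$ and $\gamma$. If $\gamma^i$ are inscribed geodesic polygons which contain the break points of $\gamma$ and have mesh tending to $0$, then $\hol(A,\gamma^i)\to\hol(A,\gamma)$.
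\end{proposition}

\begin{proof}
We may assume that $\gamma\in\mcC^{1,\beta}([0,1],V)$. Let $a$ be additive with $|a|_{\log}\le1$, and put $\Xi_{st}=a([\gamma_s,\gamma_t])$. For $s<u<t$, the point $\gamma_u$ is within $O(|t-s|^{1+\beta})$ of some $z\in[\gamma_s,\gamma_t]$. Comparing $[\gamma_s,\gamma_u]$ with $[\gamma_s,z]$, and $[\gamma_u,\gamma_t]$ with $[z,\gamma_t]$, we get
\[
|\Xi_{st}-\Xi_{su}-\Xi_{ut}|\lesssim_\gamma|t-s|^{1+\beta/3}\;.
\]
By the sewing lemma \cite[Ch.~4]{FH20}, the Riemann sums of $\Xi$ converge to the increments of a path $X^a$, at a rate independent of $a$. Moreover, every Riemann sum over $[s,t]$ is within $O(|t-s|^{1+\beta/3})$ of $\Xi_{st}$. Thus $X^a$ and the corresponding paths for the $\gamma^i$ are bounded in $\mcC^\alpha$ for each $\alpha<1$, and the latter converge uniformly to $X^a$.

For regular $a$, the path $X^a$ is the line integral along $\gamma$. The uniform rate shows that $X^{A_k}\to X^A$ uniformly. By interpolation, both convergences hold in $\mcC^{3/4}$. The claims follow from the continuity of the solution map of the Young equation $\mrd y=y\,\mrd X$.
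\end{proof}

\begin{remark}
Work in a smooth coordinate chart. By the proof, the integral of $A\in\Omega_{\log}(P)$ along a straight line of length $r$ is $O(r\log^{3/4}(1/r))$. Integrating by parts along lines parallel to the axes shows that $A$ defines a distribution, whose pairing with a test function rescaled to width $r$ is $O(\log^{3/4}(1/r))$. In particular, $A\in\mcC^{-\kappa}$ for all $\kappa>0$.
\end{remark}

\section{Deterministic bounds}\label{sec:det}

In this section $H$ is one of the two groups $\mfz$ and $K$. We are given $y\in H$ and the form of level $0$
\begin{equation}\label{eq:abar}
\bar a=(1-x_2)\log y\;\mrd x_1\;,
\end{equation}
whose holonomy around $\partial Q$ is $y$. We are also given an $H$-valued field $U$ on the bonds of all the $\Lambda_n$. We assume that $U$ is multiplicative under concatenation and that $U(b)=\exp\bar a(b)$ for bonds $b\subset\partial Q$. All gauge transformations will be equal to $1$ on $\partial Q$.

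\subsection{The initial gauge}

\begin{lemma}\label{lem:fill}
For each $L$ there is $C_L$ such that every $L$-Lipschitz map $\partial Q\to K$ has a $C_L$-Lipschitz extension to $Q$. The extension can be chosen measurably.
\end{lemma}

\begin{proof}
By Arzel\`a--Ascoli, there are finitely many Lipschitz loops such that every $L$-Lipschitz loop is uniformly within half the injectivity radius of one of them. Each of these has a Lipschitz filling, since $K$ is simply connected. Join the given loop to the first nearby one by geodesics across a collar of $\partial Q$.
\end{proof}

\begin{lemma}\label{lem:initial}
Let $H=K$. For every $\eps>0$ there exist $\eps'>0$ and an integer $r$ with the following property. If $N\ge r$ is an integer and $|U(\partial p)|\le\eps'$ for all $p\in\mcP_N$, then there is a gauge transformation $g$ on $\Lambda_N$ such that $|U^g(b)|\le\eps$ for all bonds $b$ of $\Lambda_N$. It is a measurable function of the restriction of $U$ to $\Lambda_N$.
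\end{lemma}

\begin{proof}
Let $D$ be the diameter of $K$, and take $\eps'\le4^{-r}$. Each bond $e$ of $\Lambda_{N-r}$ consists of $2^r$ bonds of $\Lambda_N$. Define $g_1$ on the vertices lying on the grid of $\Lambda_{N-r}$ so that it equals $1$ on $\partial Q$ and at the vertices of $\Lambda_{N-r}$, and so that $U^{g_1}(b)=\exp(2^{-r}\log U(e))$ for $b\subset e\not\subset\partial Q$. Then $|U^{g_1}(b)|\le D2^{-r}$ on this grid.

Fix $q\in\mcP_{N-r}$, and let $g_2$ be an axial gauge in $q$. In this gauge each bond variable is a product of at most $2^r$ conjugates of plaquette variables, so $|U^{g_2}(b)|\le2^{-r}$. Therefore $h=g_1g_2^{-1}$ moves by at most $(D+1)2^{-r}$ along each bond of $\partial q$. Interpolate $h$ by geodesics, rescale $q$ to $Q$, and apply Lemma~\ref{lem:fill}. This extends $h$ to $q$ with steps at most $C2^{-r}$, where $C$ does not depend on $r$. The transformation $g=hg_2$ agrees with $g_1$ on $\partial q$, and $|U^g(b)|\le(C+1)2^{-r}$ in $q$. It remains to take $r$ large.
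\end{proof}

\subsection{The minimax gauge}

For a union $D$ of cells of a square lattice, we write $\#\partial D$ for the number of bonds in its boundary.

\begin{lemma}\label{lem:minimax}
Let $\Psi$ be a real form on a square lattice in a square $q$, vanishing on the bonds of $\partial q$. Let
\[
\mcS=\max_{D\ne\emptyset}\frac{|\Psi(\partial D)|}{\#\partial D}\;,
\]
where $D$ runs over unions of cells in $q$. There is a function $\phi$ on the vertices, vanishing on $\partial q$ and depending measurably on $\Psi$, such that $|\Psi(b)-\mrd\phi(b)|\le3\mcS$ for all bonds $b$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a closed lattice path with $\#\gamma$ steps and winding number function $\omega$. Then
\[
\Psi(\gamma)=\sum_{j\ge1}\Psi(\partial\{\omega\ge j\})-\Psi(\partial\{\omega\le-j\})\;.
\]
These boundaries have at most $\#\gamma$ bonds in total, so $|\Psi(\gamma)|\le\mcS\,\#\gamma$. A path $\gamma$ from $\partial q$ to $\partial q$ can be closed up along $\partial q$ with at most $2\#\gamma$ further steps, so it satisfies $|\Psi(\gamma)|\le3\mcS\,\#\gamma$. It follows that
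\[
\phi(x)=\min\big\{\Psi(\gamma)+3\mcS\,\#\gamma\ :\ \gamma\text{ a lattice path from }\partial q\text{ to }x\big\}
\]
is finite and vanishes on $\partial q$. For each bond $(x,x')$ we have $\phi(x')\le\phi(x)+\Psi(x,x')+3\mcS$. Apply this to both orientations of the bond.
\end{proof}

\subsection{The iteration}\label{subsec:iteration}

Fix an integer starting level $N$. For $H=\mfz$ we take $N=0$ and begin with $g=1$. For $H=K$ we take $N\ge1$ and begin with the gauge of Lemma~\ref{lem:initial} if the hypotheses of that lemma hold, and with $g=1$ otherwise. Define
\[
J_0=1\;,\qquad J_{k+1}=\lceil3J_k/2\rceil\;,\qquad n_k=N+J_k-1\;.
\]
The $k$-th \emph{block} consists of the levels $n\in[n_k,n_{k+1})$. At every stage, the \emph{current form} is $a=\log U^g$, evaluated on the bonds of the current lattice that point rightwards or upwards.

\subsubsection*{Bisection step}
To pass from $\Lambda_n$ to $\Lambda_{n+1/2}$, extend $g$ to the midpoint of each bisected bond $b$ in the unique way which gives $U^g$ the value $\exp(\frac12a(b))$ on both halves.

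Consider $p\in\mcP_n$ with $e_p$ vertical, the horizontal case being symmetric. Let $b,t,l,r$ be the values of $a$ on the sides of $p$. Based at the bottom of $e_p$, the holonomies around the left half of $p$ and around $p$ are
\begin{equation}\label{eq:uy}
u_p=U^g(e_p)e^{-t/2}e^{-l}e^{b/2}\;,\qquad y_p=e^{b/2}e^re^{-t}e^{-l}e^{b/2}\;.
\end{equation}
The holonomy around the right half is $y_pu_p^{-1}$. Set
\[
v_p=u_py_p^{-1/2}\;,\qquad w_p=\log v_p\;.
\]
When $H=K$, we redefine $w_p=0$ unless $|y_p|\le r_1$ and $|v_p|\le r_1$. Here $r_1>0$ is a small constant depending only on $K$, chosen in Lemma~\ref{lem:subgauss}. Finally, let
\[
\psi_n=\sum_{p\in\mcP_n}w_p\theta_p\;,\qquad\Psi_k=\sum_{n_k\le n<n_{k+1}}\psi_n\;.
\]

\subsubsection*{Minimax step}
The form $\Psi_k$ has level $n_{k+1}$ and vanishes along the grid of $\Lambda_{n_k}$. On reaching level $n_{k+1}$, apply Lemma~\ref{lem:minimax} to each coordinate of $\Psi_k$ in each $q\in\mcP_{n_k}$. This gives a function $\phi_k$ which vanishes on the grid of $\Lambda_{n_k}$. Replace $g$ by $e^{\phi_k}g$, and go on to the next block.

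\medskip
Let $a_k$ be the current form at the start of block $k$, and define $R_k$ by
\begin{equation}\label{eq:Rk}
a_{k+1}-a_k=\Psi_k-\mrd\phi_k+R_k\;.
\end{equation}
By construction, $a_{k+1}=a_k$ along the grid of $\Lambda_{n_k}$, and $a_k=\bar a$ along $\partial Q$. The holonomy of $a_k$ along any bond of $\Lambda_{n_k}$ is exactly $U^g$. If $H=\mfz$, then $R_k=0$.

\begin{proposition}\label{prop:det}
For each $C_*$ there exist $\eps,\eps'>0$ and $N_0$ with the following property. Assume one of the following:
\begin{itemize}
\item $H=\mfz$ and $\lambda\ge1$;
\item $H=K$, $N\ge N_0$, $\lambda=\eps2^N$, and $|U(\partial p)|\le\eps'$ for all cells $p$ of level at least $N$.
\end{itemize}
Assume also that, for all $k$ and all $n$ in block $k$,
\begin{equation}\label{eq:linear}
\|\psi_n\|\le C_*\lambda J_k^{1/2}\;,\qquad\|\Psi_k-\mrd\phi_k\|\le C_*\big(J_k^{3/4}+\lambda J_k^{1/2}\big)\;.
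\end{equation}
Then, with constants depending only on $C_*$ and $G$,
\begin{equation}\label{eq:detbounds}
\|\mrd\phi_k\|\lesssim\lambda J_k^2\;,\qquad|\phi_k|_\infty\lesssim\lambda J_k^22^{-n_k}\;,\qquad\|R_k\|\lesssim\lambda J_k^42^{-J_k}\;.
\end{equation}
If $H=K$, then also $\|a_0\|\le\lambda$.
\end{proposition}

\begin{proof}
Block $k$ has $O(J_k)$ levels. We will take $N_0$ so large that $\lambda\ge1$. Then \eqref{eq:linear} gives $\|\Psi_k\|+\|\mrd\phi_k\|\lesssim\lambda J_k^2$. The bound on $\phi_k$ follows because $\phi_k$ vanishes on the grid of $\Lambda_{n_k}$. This settles the case $H=\mfz$.

Let $H=K$. The implicit constants below do not depend on $\eps$. Given $\eps$, take $\eps'\le r_1/2$ and $N_0\ge r$ as in Lemma~\ref{lem:initial}. Then $\|a_0\|\le\lambda$, and $w_p=\log v_p$ for all cells.

Define the \emph{error} of a bisection step as the change in the current form minus $\psi_n$. Define the error of a minimax step as the change plus $\mrd\phi_k$. Then $R_k$ is the sum of the errors in block $k$. Suppose inductively that the norms of all errors made so far add up to at most $\lambda$, and that we are in block $k$. Write $J=J_k$. By \eqref{eq:linear}, the current form has norm $\lesssim\lambda J^2$. Its values on bonds of level $n$, and the $w_p$ with $p\in\mcP_n$, are therefore
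\[
O(2^{-n}\lambda J^2)=O(\eps J^22^{-J})\;.
\]
The same bound with $n=n_k$ holds for $\phi_k$. For small $\eps$ we may thus use the Campbell--Baker--Hausdorff formula.

In a bisection step, \eqref{eq:uy} gives $U^g(e_p)=e^{w_p}y_p^{1/2}e^{-b/2}e^le^{t/2}$. Since $\log y_p=b+r-t-l$ to first order,
\[
\log U^g(e_p)=w_p+\tfrac12(l+r)+O(4^{-n}\lambda^2J^4)\;.
\]
There is no error on the other bonds, so the error has norm $O(2^{-n}\lambda^2J^4)$.

In the minimax step, let $x$ and $\eta$ be the values of the current form and of $\mrd\phi_k$ on a bond, and let $\varphi$ be the value of $\phi_k$ at its starting point. The error on this bond is $\log(e^\varphi e^xe^{-\varphi-\eta})-x+\eta$. This smooth function of $(\varphi,x,\eta)$ vanishes to second order at the origin, and vanishes identically when $x=\eta=0$. It is therefore $O((|\varphi|+|x|+|\eta|)(|x|+|\eta|))$, and the error has norm $O(2^{-n_k}\lambda^2J^4)$.

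The errors in block $k$ thus add up to $O(2^{-n_k}\lambda^2J_k^4)=O(\eps\lambda J_k^42^{-J_k})$. For $\eps$ small, the sum over all $k$ is at most $\lambda$. This closes the induction and proves \eqref{eq:detbounds}.
\end{proof}

\section{Probabilistic bounds}\label{sec:prob}

\subsection{Sampling the lattice fields}\label{subsec:sampling}

Take a smooth triangulation of $\Sigma$ and cut each triangle into three quadrilaterals. This gives a graph $\G_0$ with a diffeomorphism $\kappa_f:Q\to f$ onto each closed face. We may assume that $\kappa_f$ has constant Jacobian. Indeed, if $\varrho$ is its Jacobian normalised to have integral $1$, compose $\kappa_f$ with the inverse of the diffeomorphism
\[
(x_1,x_2)\mapsto\Big(\int_0^{x_1}\!\!\int_0^1\varrho(s,t)\,\mrd t\,\mrd s\,,\ \frac{\int_0^{x_2}\varrho(x_1,t)\,\mrd t}{\int_0^1\varrho(x_1,t)\,\mrd t}\Big)\;.
\]
The maps $\kappa_f$ need not match along common edges. Let $\G_n$ be the union of the graphs $\kappa_f(\Lambda_n)$.

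Fix a Lipschitz section $s$ of $P$ over the edges of $\G_0$, and a smooth section $s_f$ over each face. On $\partial f$ we have $s=s_f\tau_f$ for a loop $\tau_f$ in $G$. Let $z^0_f\in\Gamma$ be the inverse of its homotopy class. The class $o(P)$ is the coset of $z^0$.

Sample a pair $(U,z)$ with the weight appearing in \eqref{eq:DS} for $\G_0$, using a bounded measurable lift $\hat U$. Then $|z|$ has Gaussian tails. Write $z_f=z^0_fc(\partial f)$. Since $\Gamma$ is a finitely generated Abelian group, we can choose $c$ with $|c|\lesssim1+|z|$. Put $X_e=\log(\hat U(e)c(e))$ and $Z_0=1+\max_e|X_e|$. Then $Z_0$ has Gaussian tails, and the $K$-components of the $X_e$ are bounded.

Put on each edge $e$ the connection $X_e\,\mrd t$, in the section $s$ and for a fixed parametrisation of $e$ by $[0,1]$. In the section $s_f$, its $\tilde G$-valued holonomy $y_f$ around $\partial f$ is conjugate to $\hat U(\partial f)z_f$. It therefore differs on $\partial Q$ from the form $\bar a_f$, given by \eqref{eq:abar} with $y=y_f$, by a gauge transformation that is a closed loop in $\tilde G$. The Lipschitz constant of this loop is $O(1)$ in $K$ and $O(Z_0)$ in $\mfz$. Extend it to $Q$ with constants of the same order, using Lemma~\ref{lem:fill} for the $K$-component.

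We obtain Lipschitz sections $\sigma_f$ over the faces, and a connection $B$ on $P$ which equals $\bar a_f$ in the section $\sigma_f$. It is regular because its tangential components match along the edges. Let $h$ be the transition function from $\sigma_f$ to the section over a ball $V$. The centre acts trivially, so $|\mrd\Ad_h|_\infty\lesssim1$. The central part of $\mrd h\,h^{-1}$ is closed, so $|B|_\infty+|\mrd B|_\infty\lesssim Z_0$ in $V$.

For a $\mfg$-valued form $a$ on $Q$ which vanishes along $\partial Q$, let $Ta$ be the form on $V$ equal to $\Ad_h(\kappa_f^{-1})^*a$ on $f$ and to $0$ elsewhere. We suppress $f$ and $V$ from this notation. Adding $Ta$ in every $V$ to a connection on $P$ gives another connection on $P$. Moreover,
\begin{equation}\label{eq:T}
|Ta|_\infty\lesssim|a|_\infty\;,\qquad|\mrd Ta|_\infty\lesssim|a|_\infty+|\mrd a|_\infty\;.
\end{equation}

Next we sample in each face a $\tilde G$-valued field $U$ as in Section~\ref{sec:det}. On $\partial Q$ it is $\exp\bar a_f$. To go from level $n$ to level $n+\frac12$, first split each bisected interior bond, giving its value to the first half and $1$ to the second. Then sample the variables $U(e_p)$, conditionally independently, with densities proportional to
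\begin{equation}\label{eq:bridge}
\hk_s(U(\partial p'))\,\hk_s(U(\partial p''))\;,\qquad s=\tfrac12|f|4^{-n}\;.
\end{equation}
Let $\mcF_n$ be generated by the data on $\G_0$ and by all the fields up to level $n$.

Choosing $U(e_p)\in\tilde G$ is the same as choosing its projection to $G$ together with a factorisation $z_p=z_{p'}z_{p''}$ in $\Gamma$. So \eqref{eq:bridge} is the conditional law of a new edge under \eqref{eq:DS}. By induction, the projected fields, joined along $\G_0$ by the holonomies of $B$, have law $\mu_P^{\G_n}$ modulo gauge.

In particular, fix a cell $p$ of level $n\ge1$ and put $s=|f|4^{-n}$. Given $\mcF_0$, the $K$-component of $U(\partial p)$ is conjugate to a variable with density $\hk_s(u)\hk_{|f|-s}(u^{-1}y_f)/\hk_{|f|}(y_f)\lesssim\hk_s(u)$, all kernels being those of $K$. A union bound gives, for each $\eps'>0$, constants $c,C>0$ such that
\begin{equation}\label{eq:small}
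\P\big[\text{the $K$-component of $U(\partial p)$ exceeds $\eps'$ for some $p$ of level}\ge N\big]\le Ce^{-c4^N}\;.
\end{equation}

\subsection{Linear estimates}

Fix a face $f$, a factor $H$ and a deterministic starting level $N$. Run the iteration of Section~\ref{subsec:iteration} on the $H$-component of $U$. The gauge used to define $w_p$ for $p\in\mcP_n$ is $\mcF_n$-measurable, since a minimax step only uses levels that have already been sampled. The constants in this subsection do not depend on $N$ or on the initial gauge.

\begin{lemma}\label{lem:subgauss}
Let $r_1$ be small enough. For any finite family of $\mcF_0$-measurable linear functionals $c_p$, indexed by cells of levels at least $N$,
\begin{equation}\label{eq:subgauss}
\E\Big[\exp\Big(\sum_pc_p(w_p)\Big)\,\Big|\,\mcF_0\Big]\le\exp(C\sigma^2)\;,\qquad\text{where }\sigma^2=\sum_p|p|\,|c_p|^2\;.
\end{equation}
\end{lemma}

\begin{proof}
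Given $\mcF_n$, the variables $w_p$ with $p\in\mcP_n$ are independent. By successive conditioning, it suffices to show that each is conditionally symmetric and sub-Gaussian with variance parameter $O(|p|)$.

Write $y=y_p$. By \eqref{eq:bridge} and conjugation invariance, $v_p$ has conditional density
\[
\frac{\hk_s(vy^{1/2})\,\hk_s(v^{-1}y^{1/2})}{\hk_{2s}(y)}\;.
\]
This is invariant under $v\mapsto v^{-1}$, so $w_p$ is symmetric. If $H=\mfz$, it is Gaussian with covariance $s/2$ times the identity.

Let $H=K$ and $d=\dim K$. The short time asymptotics of the heat kernel \cite{Mol75} give $\hk_s(x)\asymp s^{-d/2}e^{-|x|^2/2s}$, uniformly for bounded $s$ and for $x$ near the identity. Consider the function
\[
w\mapsto|e^wy^{1/2}|^2+|e^{-w}y^{1/2}|^2\;.
\]
It is even, equals $|y|^2/2$ at $w=0$, and is smooth in $(w,y)$ near $(0,1)$, where its Hessian in $w$ is $4\,\mathrm{Id}$. For small $r_1$ it is therefore at least $|y|^2/2+|w|^2$ whenever $|w|,|y|\le r_1$. Apart from an atom at $0$, the conditional law of $w_p$ thus has density $\lesssim s^{-d/2}e^{-|w|^2/2s}$. Together with symmetry, this gives the claim.
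\end{proof}

We call $\sigma^2$ the \emph{variance proxy} of the sum in \eqref{eq:subgauss}. The sum exceeds $Cu\sigma$ in absolute value with probability at most $2e^{-u^2}$.

We need two known results. The first is the Gaussian form of the Leighton--Shor theorem. We take it from \cite[Thm.~1.6, Prop.~2.2 and the proof following it]{DW23}, where it is traced back to \cite{Tal14}. It is stated there for connected sets. The maximum over all sets is the same, because both numerator and denominator add over connected components.

\begin{theorem}\label{thm:LS}
Let $(\xi_p)$ be independent standard Gaussians indexed by the cells of an $m\times m$ square lattice, $m\ge2$. With universal constants,
\[
\E\max_{D\neq\emptyset}\frac{|\sum_{p\subset D}\xi_p|}{\#\partial D}\asymp(\log m)^{3/4}\;.
\]
\end{theorem}

The second is Talagrand's comparison inequality, a consequence of the majorising measure theorem; see \cite{Tal14} and \cite[Sec.~8.6]{Ver18}.

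\begin{theorem}\label{thm:Tal}
Let $X$ be a random vector in $\R^d$ with $\E e^{\langle F,X\rangle}\le e^{|F|^2/2}$ for all $F\in\R^d$, and let $\xi$ be a standard Gaussian vector. For finite $\mathcal T\subset\R^d$ and $u\ge0$, with probability at least $1-2e^{-u^2}$,
\[
\max_{F\in\mathcal T}|\langle F,X\rangle|\le C\Big(\E\max_{F\in\mathcal T}|\langle F,\xi\rangle|+u\max_{F\in\mathcal T}|F|\Big)\;,
\]
where $C$ is universal.
\end{theorem}

\begin{proposition}\label{prop:linear}
Let $\lambda^2\ge N+1$. With probability at least $1-Ce^{-\lambda^2}$, the following hold for all $n\ge N$, all $k\ge0$, and all segments $\ell,\bar\ell$ in any $V$.
\begin{enumerate}
\item[(a)] $\|\psi_n\|\lesssim\lambda+\sqrt n$.
\item[(b)] $\|\Psi_k-\mrd\phi_k\|\lesssim J_k^{3/4}+\lambda J_k^{1/2}$.
\item[(c)] $|T\psi_n(\ell)|\lesssim(\lambda+\sqrt n)(|\ell|2^{-n})^{1/2}$.
\item[(d)] If $0<\delta=d(\ell,\bar\ell)\le|\ell|\wedge2^{-n}$, then
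\[
|T\psi_n(\Box(\ell,\bar\ell))|\lesssim\big(\lambda+\log^{1/2}(1/\delta)\big)(|\ell|\delta)^{1/2}(2^n\delta)^{1/2}\;.
\]
\end{enumerate}
In particular, \eqref{eq:linear} holds on this event, with $C_*$ independent of $N$ and $\lambda$.
\end{proposition}

\begin{proof}
Note that $\lambda+\sqrt n\lesssim\lambda J_k^{1/2}$ for $n$ in block $k$. The last assertion therefore follows from (a) and (b).

(a) Each coordinate of $w_p$ has variance proxy $4^{-n}$. Take $u=C(\lambda+\sqrt n)$ and sum over the $4^n$ cells and over $n$.

(b) Fix $q\in\mcP_{n_k}$ and a coordinate of $\Psi_k$. Let $X=(\Psi_k(\partial p))_p$, where $p$ runs over the cells of level $n_{k+1}$ in $q$. They form an $m\times m$ lattice with $1\lesssim\log m\lesssim J_k$. View a vector $F$ as a function constant on these cells, so that $\langle F,X\rangle=\int_qF\,\mrd\Psi_k$. By \eqref{eq:Bessel}, this sum has variance proxy at most $4\cdot4^{-n_{k+1}}|F|^2$, where $|F|$ is the Euclidean norm.

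Apply Theorem~\ref{thm:Tal} to a constant multiple of $2^{n_{k+1}}X$ and to the vectors $\mathbf 1_D/\#\partial D$. By the isoperimetric inequality, these vectors have norm at most $\frac14$. With Theorem~\ref{thm:LS}, we find that the quantity $\mcS$ in Lemma~\ref{lem:minimax} satisfies
\[
2^{n_{k+1}}\mcS\lesssim J_k^{3/4}+u
\]
with probability at least $1-2e^{-u^2}$. Take $u=C(\lambda+\sqrt{n_k})$ and sum over the $4^{n_k}$ squares $q$ and over $k$.

(c) We work on the event in (a). There the claim is immediate for $|\ell|\le2^{-n}$. For a fixed $\ell$, let $l_p$ be the length of $\ell\cap\kappa_f(p)$. Then $l_p\lesssim2^{-n}$ and $\sum_pl_p\lesssim|\ell|$. The coefficient of $w_p$ in $T\psi_n(\ell)$ is $O(2^nl_p)$, so the variance proxy is
\begin{equation}\label{eq:proxy}
\lesssim\sum_pl_p^2\lesssim|\ell|2^{-n}\;.
\end{equation}
A union bound with $u=C(\lambda+\sqrt n)$ proves (c) for the $O(2^{8n})$ segments with endpoints in a $4^{-n}$-net of $V$. By (a), \eqref{eq:T} and \eqref{eq:stokes1}, moving the endpoints by $\eta$ changes $T\psi_n(\ell)$ by
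\begin{equation}\label{eq:move}
O\big((\lambda+\sqrt n)2^n\eta\big)\;.
\end{equation}
For $\eta=4^{-n}$ and $|\ell|\ge2^{-n}$, this is within the claimed bound.

(d) Fix an integer $i$ with $n\le i+1$, and segments with $d(\ell,\bar\ell)\lesssim2^{-i}\lesssim|\ell|$. Let $\Phi$ be the homotopy of Section~\ref{sec:hol}, and let $t_p$ be the measure of the set of $t$ for which $\Phi([0,1],t)$ meets $\kappa_f(p)$. For such $t$, the point $\ell(t)$ is within $O(2^{-n})$ of $\kappa_f(p)$. Hence $|\ell|t_p\lesssim2^{-n}$ and $\sum_pt_p\lesssim1$. By Stokes' theorem, the coefficient of $w_p$ in $T\psi_n(\Box(\ell,\bar\ell))$ is $O(4^n2^{-i}|\ell|t_p)$. The variance proxy is therefore
\[
\lesssim4^{n-i}|\ell|^2\sum_pt_p^2\lesssim2^n4^{-i}|\ell|\;.
\]
Take a union bound, with $u=C(\lambda+\sqrt i)$, over $i$, over $n\le i+1$, and over the $O(2^{24i})$ such pairs with endpoints in an $8^{-i}$-net. A general pair with $2^{-i-1}<\delta\le2^{-i}$ is then covered by \eqref{eq:move} with $\eta=8^{-i}$.
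\end{proof}

\subsection{Construction of the connection}

Fix $C_*$ from Proposition~\ref{prop:linear}, and then $\eps,\eps',N_0$ from Proposition~\ref{prop:det}. From now on constants may depend on these choices.

For an integer $M$, put $\lambda=\eps2^M$. We take $M\ge M_0$, where $M_0\ge N_0$ is so large that $\lambda^2\ge M+1$ for all such $M$. In each face, run the iteration with $N=M$ for $H=K$, and with $N=0$ for $H=\mfz$. Define regular connections on $P$ by
\[
A^M_k=B+\sum_{f,H}T\big(a_k^{f,H}-\bar a_f^H\big)\;,
\]
where $\bar a^H_f$ is the $H$-component of $\bar a_f$.

Let $E_M$ be the event on which $Z_0\le\lambda$, the event in \eqref{eq:small} with $N=M$ occurs in no face, and the conclusions of Proposition~\ref{prop:linear} hold for all $f$ and $H$. Then $\P[E_M^c]\le Ce^{-c4^M}$. If $M_*$ is the first $M\ge M_0$ for which $E_M$ holds, it follows that $2^{M_*}$ has Gaussian tails.

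\begin{proposition}\label{prop:reg}
On $E_M$, the connections $A_k^M$ satisfy \eqref{eq:growth} and \eqref{eq:area} with $Z=C2^M$, uniformly in $k$. They converge uniformly on segments to some $A^M\in\Omega_{\log}(P)$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:det} applies to every pair $(f,H)$, and $2^N\lesssim\lambda$. Thus $|A^M_0|_\infty\lesssim\lambda$ and $|\mrd A^M_0|_\infty\lesssim\lambda^2$. By \eqref{eq:stokes2}, $A_0^M$ obeys both bounds.

It remains to treat, for fixed $f$ and $H$, the increments $\Delta_k=T(a_{k+1}-a_k)$. Put $\chi_k=\Ad_h\phi_k$, extended by zero outside $f$, and $\rho_k=TR_k+(\mrd\Ad_h)\phi_k$. By \eqref{eq:Rk},
\begin{equation}\label{eq:Delta}
\Delta_k=\sum_{n_k\le n<n_{k+1}}T\psi_n-\mrd\chi_k+\rho_k\;.
\end{equation}
Write $J=J_k$. Since $R_k$ has level $n_{k+1}\le N+\frac32J$, the bounds \eqref{eq:detbounds} and \eqref{eq:T} give
\begin{equation}\label{eq:chirho}
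|\chi_k|_\infty+|\rho_k|_\infty\lesssim\lambda J^42^{-J}\;,\qquad|\mrd\rho_k|_\infty\lesssim\lambda^2J^42^{J/2}\;.
\end{equation}

We have two bounds for $\Delta_k(\ell)$. From (b) and \eqref{eq:detbounds},
\begin{equation}\label{eq:low}
|\Delta_k|_\infty\lesssim J^{3/4}+\lambda J^{1/2}\;.
\end{equation}
From (c), \eqref{eq:Delta} and \eqref{eq:chirho},
\begin{equation}\label{eq:high}
|\Delta_k(\ell)|\lesssim\lambda J^4\big(|\ell|^{1/2}2^{-J/2}+2^{-J}\big)\;.
\end{equation}
The second bound is summable in $k$ uniformly in $\ell$, which proves convergence.

To prove \eqref{eq:growth}, use \eqref{eq:low} for the blocks with $J_k\le2\log_2(1/|\ell|)$. Since $J_k$ grows geometrically, these blocks contribute
\[
\lesssim|\ell|\big(\log^{3/4}(1/|\ell|)+\lambda\log^{1/2}(1/|\ell|)\big)\;.
\]
For the other blocks $2^{-J/2}\le|\ell|$, so \eqref{eq:high} is $\lesssim\lambda|\ell|J^42^{-J/4}$. They contribute $O(\lambda|\ell|)$ in total.

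To prove \eqref{eq:area}, note that $\mrd\chi_k$ integrates to zero around $\Box=\Box(\ell,\bar\ell)$. By \eqref{eq:stokes2} and \eqref{eq:chirho},
\[
\sum_k|\rho_k(\Box)|\lesssim\lambda^{3/2}|\ell|\delta^{1/2}\sum_kJ_k^42^{-J_k/4}\lesssim\lambda^{3/2}(|\ell|\delta)^{1/2}\;.
\]
For $T\psi_n$, use (d) when $2^{-n}\ge\delta$, and apply (c) to the four sides of $\Box$ when $2^{-n}<\delta$. Both series are dominated by their terms with $2^{-n}\asymp\delta$. Hence
\[
\sum_n|T\psi_n(\Box)|\lesssim\big(\lambda+\log^{1/2}(1/\delta)\big)(|\ell|\delta)^{1/2}\;.\qedhere
\]
\end{proof}

We now define $A=A^{M_*}$.

\subsection{Identification of the law}

For $L\ge1$, let $\mcC_L$ be the set of piecewise smooth $L$-Lipschitz paths $\gamma:[0,1]\to\Sigma$ whose length inside any ball of radius $r$ is at most $Lr$, for all $r>0$.

\begin{lemma}\label{lem:cont}
If $\gamma_i,\gamma\in\mcC_L$ and $\gamma_i\to\gamma$ uniformly, then $\hol(A,\gamma_i)\to\hol(A,\gamma)$ in probability, in the fixed local sections at the endpoints.
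\end{lemma}

\begin{proof}
We may assume that all paths lie in one ball $V$. It suffices to treat $A^M$ on $E_M$ for a fixed $M$, and we allow constants to depend on $L$ and $M$.

For $\gamma\in\mcC_L$, let $X^k_\gamma(t)=A^M_k(\gamma|_{[0,t]})$. As in \eqref{eq:proxy}, $T\psi_n(\gamma|_{[0,t]})$ has variance proxy $O(2^{-n})$. Its maximum over $t\in2^{-n}\mathbb Z\cap[0,1]$ therefore has expectation $O((n+1)^{1/2}2^{-n/2})$. On $E_M$, part (a) of Proposition~\ref{prop:linear} controls the times in between. With \eqref{eq:Delta} and \eqref{eq:chirho}, we obtain
\[
\E\big[\mathbf 1_{E_M}|X^{k+1}_\gamma-X^k_\gamma|_\infty\big]\lesssim J_k^42^{-J_k/2}\;.
\]
By \eqref{eq:low}, the same difference is $O(J_k)$-Lipschitz on $E_M$. By interpolation, the expectations of its $\mcC^{3/4}$ norm on $E_M$ are summable in $k$, uniformly over $\gamma\in\mcC_L$.

For fixed $k$, Stokes' theorem shows that $X^k_{\gamma_i}\to X^k_\gamma$ uniformly. The Lipschitz constants are bounded, so the convergence holds in $\mcC^{3/4}$. The limits as $k\to\infty$ therefore also converge in $\mcC^{3/4}$ in probability, and we conclude by the continuity of Young equations.
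\end{proof}

Call a graph $\G$ \emph{admissible} if continuous $\Ad$-invariant functions of the holonomies along loops in $\G$ with a common base point have the same expectation for $A$ as under $\mu^\G_P$.

\begin{proposition}\label{prop:law}
Every graph with geodesic edges is admissible.
\end{proposition}

\begin{proof}
\emph{Step 1: lattices.} Along the edges of $\G_0$ we have $A=B$. Along any other bond of $\G_n$, the connections $A_k^{M_*}$ eventually do not depend on $k$, and their holonomy is the projection of $U^g$. By Section~\ref{subsec:sampling}, $\G_n$ is admissible. This remains true if further vertices are added on the edges of $\G_0$.

\emph{Step 2: polygonal graphs.} Suppose that each edge of $\G$ is a concatenation of arcs of edges of $\G_0$ and of images under the maps $\kappa_f$ of straight segments with dyadic endpoints. Let $\gamma$ be one of these straight segments, not parallel to an axis. For large $n$, choose a monotone staircase $\gamma_n$ in $\Lambda_n$ with the same endpoints, which otherwise lies strictly on one side of $\gamma$ and stays within $O(2^{-n})$ of it. Then $\gamma\gamma_n^{-1}$ is a simple loop in one face, enclosing area $O(2^{-n})$.

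The union of $\G$ and $\G_n$ refines both graphs. By \eqref{eq:dom}, under the discrete YM measure on this union the holonomy of $\gamma\gamma_n^{-1}$ tends to $1$ in probability. On the other hand, the staircases lie in a common class $\mcC_L$, so $\hol(A,\gamma_n)\to\hol(A,\gamma)$ in probability by Lemma~\ref{lem:cont}. Step 1 now shows that $\G$ is admissible.

\emph{Step 3: limits.} Let $\G^i$ be admissible graphs which are images of $\G$ under homeomorphisms converging uniformly to the identity, and suppose that all their edges lie in one class $\mcC_L$. The areas of the faces converge, so the densities \eqref{eq:DS} converge. By Lemma~\ref{lem:cont}, $\G$ is admissible.

A graph with geodesic edges is reached from the graphs of Step 2 by three successive limits of this kind. First, move it by diffeomorphisms close to the identity in $\mcC^2$ into general position with respect to $\G_0$. It is then cut by $\G_0$ into finitely many smooth arcs, which meet each other and the edges of $\G_0$ at non-zero angles, apart from the arcs lying in $\partial\Sigma$. Second, replace the arcs not lying in $\partial\Sigma$ by fine inscribed polygons in the coordinates $\kappa_f$. Third, move the corners of these polygons to nearby dyadic points. A corner on an interior edge of $\G_0$ is replaced by two dyadic points of that edge, one for each adjacent face, joined along the edge.
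\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is Proposition~\ref{prop:reg}, with $Z=C2^{M_*}$. Holonomies are defined by Proposition~\ref{prop:hol}. Finitely many piecewise geodesic loops always lie in a graph with geodesic edges, so Proposition~\ref{prop:law} gives (ii) for such loops. For piecewise $\mcC^{1,\beta}$ loops, pass to the limit along inscribed geodesic polygons, using Proposition~\ref{prop:hol}.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Inside the given ball, take a small geodesic triangle $f$ which is a face of some graph with geodesic edges. Near an interior point of $f$, use Fermi coordinates in which the horizontal lines are the geodesics normal to a fixed geodesic. For a large integer $n$, put $\eta=2^{-n}$ and $m=\lfloor2^{n/10}\rfloor$. Join neighbouring points of the array $(i\eta,j\eta)$, $0\le i,j\le m$, by geodesics. This gives an $m\times m$ lattice whose bonds have length comparable to $\eta$ and whose cells have area between $\eta^2/2$ and $2\eta^2$.

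We first work under the free measure, in the axial gauge. The plaquette variables $y_p$ are then independent with densities $\hk^G_{|p|}$, and every bond variable is a product of at most $m$ of them or their inverses \cite{Dri89}. Realise $y_p$ as a Brownian motion on $G$ at time $|p|$, and let $W_p\in\mfg$ be the value of its driving Brownian motion at that time. In a faithful unitary representation, It\^o's formula gives $\E|y_p-1-W_p|^2\lesssim\eta^4$. So, outside an event whose probability is summable in $n$, all cells satisfy
\[
|W_p|\le n\eta\;,\qquad|y_p-1-W_p|\le\eta^{3/2}\;.
\]
Let $\gamma$ be a lattice loop which uses no bond twice. Its holonomy is a word of length at most $4m^3$ in the $y_p^{\pm1}$, in which the total exponent of $y_p$ is the winding number $\omega_\gamma(p)$. Expanding the product gives
\begin{equation}\label{eq:abelian}
|U(\gamma)|=\Big|\sum_p\omega_\gamma(p)W_p\Big|+O\big(m^3\eta^{3/2}+(m^3n\eta)^2\big)\;,
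\end{equation}
and the error is $o(\eta)$ uniformly in $\gamma$.

One coordinate of $W_p$ can be written as $\eta\xi_p/\sqrt2$ plus an independent centred variable, with $\xi_p$ standard Gaussian. By Jensen's inequality and Theorem~\ref{thm:LS},
\[
\E\max_{D\ne\emptyset}\frac{|\sum_{p\subset D}W_p|}{\#\partial D}\gtrsim\eta\,n^{3/4}\;.
\]
By the isoperimetric inequality, this maximum is an $O(\eta)$-Lipschitz function of standard Gaussians. It is therefore at least half its mean, except with probability $e^{-cn^{3/2}}$. Split the oriented boundary of a maximising set $D$ into loops with no bond in common. Their winding numbers add up to $\mathbf 1_D$ and their lengths add up to $\#\partial D$. By \eqref{eq:abelian}, one of these loops satisfies
\begin{equation}\label{eq:badloop}
|U(\gamma)|\ge c\,\eta\,n^{3/4}\,\#\gamma\;.
\end{equation}

Next consider the $m$ rows of the lattice. The sums of $W_p$ over the rows are independent Gaussians, with variance at least $m\eta^2/2$ in each coordinate. Except with summable probability, one of them has norm at least $c\eta(m\log m)^{1/2}$. The boundary of this row is a polygon $\Box(\ell,\bar\ell)$ with $|\ell|=m\eta$ and $\delta=d(\ell,\bar\ell)\asymp\eta$. By \eqref{eq:abelian},
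\begin{equation}\label{eq:badrow}
|U(\Box(\ell,\bar\ell))|\ge c\,(|\ell|\delta\log(1/\delta))^{1/2}\;.
\end{equation}

The existence of a loop satisfying \eqref{eq:badloop} and of a row satisfying \eqref{eq:badrow} is a gauge invariant event. By \eqref{eq:dom} and the Borel--Cantelli lemma, it occurs almost surely for all large $n$ when $U$ is the holonomy of $A$.

Young's estimate gives $|\hol(A,b)|\le|A(b)|+O(\eta^{2\alpha})$ for each bond $b$, with a random constant. The error is $o(\eta)$ because $\alpha>\frac12$. Since $|\hol(A,\gamma)|\le\sum_{b\in\gamma}|\hol(A,b)|$, \eqref{eq:badloop} forces $|A(b)|\gtrsim\eta n^{3/4}$ for some bond $b$. This is the first assertion.

If the first upper limit is finite, we may take $\alpha=\frac34$ in Young's estimate. Then
\[
|\hol(A,\Box(\ell,\bar\ell))|\le|A(\Box(\ell,\bar\ell))|+O\big((m\eta)^{3/2}\big)\;.
\]
The error is again $o(\eta)$, and the second assertion follows from \eqref{eq:badrow}.
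\end{proof}

\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{ll}
\hline
Symbol & Meaning\\
\hline
$\Box(\ell,\bar\ell)$ & Geodesic quadrilateral spanned by two segments\\
$\mfz\times K$, $\Gamma$ & Universal cover of $G$ and the kernel of the covering map\\
$\Lambda_n$, $\mcP_n$ & Lattice of level $n$ in $Q$ and its cells\\
$e_p$, $\theta_p$, $w_p$ & Bond bisecting $p$, its form, and its random coefficient\\
$N$, $n_k$, $J_k$ & Starting level, start of block $k$, and $n_k-N+1$\\
$\psi_n$, $\Psi_k$ & Linear increments of level $n$ and of block $k$\\
$\phi_k$, $R_k$ & Minimax gauge and non-linear error of block $k$\\
$B$, $T$ & Coarse connection, and transfer of forms from $Q$ to $P$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{CDGRT26}

\bibitem[BB03]{BB03} J.~Bourgain and H.~Brezis. On the equation $\operatorname{div}Y=f$ and application to control of phases. \emph{J. Amer. Math. Soc.} 16 (2003).

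\bibitem[CCHS22]{CCHS22} A.~Chandra, I.~Chevyrev, M.~Hairer and H.~Shen. Langevin dynamic for the 2D Yang--Mills measure. \emph{Publ. Math. IH\'ES} 136 (2022).

\bibitem[CDGRT26]{CDGRT26} R.~Chhaibi, N.~V.~Dang, Y.~Guedes Bonthonneau, G.~Rivi\`ere and T.~D.~T\^o. The Yang--Mills measure on surfaces via Morse theory. arXiv:2607.24640.

\bibitem[Che19]{Che19} I.~Chevyrev. Yang--Mills measure on the two-dimensional torus as a random distribution. \emph{Comm. Math. Phys.} 372 (2019). arXiv:1808.09196.

\bibitem[CKM26]{CKM26} I.~Chevyrev, T.~Klose and A.~Mohamed. A PDE approach to the 2D Yang--Mills measure. arXiv:2607.22236.

\bibitem[COP26]{COP26} X.~Cheng, F.~Otto and M.~Palmieri. Asymptotics of a planar isoperimetric problem with a white-noise volume term. arXiv:2609.08726.

\bibitem[CS23]{CS23} I.~Chevyrev and H.~Shen. Invariant measure and universality of the 2D Yang--Mills Langevin dynamic. arXiv:2302.12160.

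\bibitem[DN26]{DN26} N.~V.~Dang and E.~Nohra. The Yang--Mills measure on compact surfaces as a universal scaling limit of lattice gauge models. arXiv:2602.08591.

\bibitem[Dri89]{Dri89} B.~K.~Driver. YM$_2$: continuum expectations, lattice convergence, and lassos. \emph{Comm. Math. Phys.} 123 (1989).

\bibitem[DW23]{DW23} J.~Ding and M.~Wirth. Correlation length of the two-dimensional random field Ising model via greedy lattice animal. \emph{Duke Math. J.} 172 (2023). Numbering as in arXiv:2011.08768.

\bibitem[FH20]{FH20} P.~K.~Friz and M.~Hairer. \emph{A Course on Rough Paths}. Second edition, Springer, 2020.

\bibitem[GKS89]{GKS89} L.~Gross, C.~King and A.~Sengupta. Two-dimensional Yang--Mills theory via stochastic differential equations. \emph{Ann. Physics} 194 (1989).

\bibitem[HMP10]{HMP10} X.~Hu, J.~Miller and Y.~Peres. Thick points of the Gaussian free field. \emph{Ann. Probab.} 38 (2010).

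\bibitem[L\'ev03]{Lev03} T.~L\'evy. Yang--Mills measure on compact surfaces. \emph{Mem. Amer. Math. Soc.} 166 (2003).

\bibitem[L\'ev06]{Lev06} T.~L\'evy. Discrete and continuous Yang--Mills measure for non-trivial bundles over compact surfaces. \emph{Probab. Theory Related Fields} 136 (2006).

\bibitem[L\'ev10]{Lev10} T.~L\'evy. Two-dimensional Markovian holonomy fields. \emph{Ast\'erisque} 329 (2010).

\bibitem[LS89]{LS89} T.~Leighton and P.~Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica} 9 (1989).

\bibitem[Mol75]{Mol75} S.~A.~Molchanov. Diffusion processes and Riemannian geometry. \emph{Russian Math. Surveys} 30 (1975).

\bibitem[Sen97]{Sen97} A.~Sengupta. Gauge theory on compact surfaces. \emph{Mem. Amer. Math. Soc.} 126 (1997).

\bibitem[Tal14]{Tal14} M.~Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes}. Springer, 2014.

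\bibitem[Ver18]{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem[Whi57]{Whi57} H.~Whitney. \emph{Geometric Integration Theory}. Princeton University Press, 1957.

\end{thebibliography}

\end{document}
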